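\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbf{H}^3}
\newcommand{\PI}{\partial_\infty}
\newcommand{\p}{\mathcal{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\claim}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Embedded $H$-Planes in Cartan--Hadamard $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Cartan--Hadamard $3$-manifold with curvature at most $-1$ and $\int^\infty e^{-r}\log\log \Vol(B_r)\,dr<\infty$. We prove that for every $H\in(-1,1)$, every Jordan curve at infinity bounds a canonical, properly embedded, stable $H$-plane. The integral condition is sharp. The planes minimize on one side, and the two-sided statement is false in general: for $0<|H|<1/2$, some smooth curve at infinity of $\BH$ bounds no embedded minimizing $H$-plane. For $H=0$ and pinched curvature, we also obtain properly embedded least area planes.
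\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the asymptotic $H$-Plateau problem for planes. Let $X$ be a Cartan--Hadamard $3$-manifold with sectional curvature $K\le -1$. Given a Jordan curve $\Gamma\subset\PI X$ and $H\in(-1,1)$, one asks for a properly embedded plane of constant mean curvature $H$ asymptotic to $\Gamma$. The mean curvature carries a sign (Section \ref{planes}). Comparison with horospheres in $\BH$ shows that the range of $H$ cannot be enlarged.

For $H=0$, the problem goes back to Anderson \cite{A1}. It was treated for $\BH$ and for cocompact metrics in \cite{Ga,So,HLS}. For general $H$ and $X=\BH$, Coskunuzer stated the existence of a properly embedded minimizing $H$-plane, first for curves with a smooth point \cite{C1}, and then for all Jordan curves \cite{C2}.

In variable curvature, Bangert and Lang \cite{BL} found area minimizing currents in pinched manifolds, and Ripoll and Tomi \cite{RTo} found minimal disks under special assumptions on the metric. Casteras, Holopainen and Ripoll \cite{CHR2} found $H$-surfaces, without control of the topology, under a convexity condition at infinity. With the upper bound $K\le-1$, that condition was known to hold when $K\ge -e^{2r}/r^{2+\e}$, where $r$ is the distance to a point \cite{RTe,CHR1}. It fails in the examples of Ancona \cite{An} and Borb\'ely \cite{Bor}.

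We find the exact growth threshold for the problem. It is doubly exponential in the curvature, and only the volume of balls is needed.

\begin{thm}\label{main}
Let $X$ be a Cartan--Hadamard $3$-manifold with $K\le-1$, whose balls about some point satisfy
\begin{equation}\label{V}
\int_1^\infty e^{-r}\log\log\Vol(B_r)\,dr<\infty .
\end{equation}
Let $\Gamma$ be any Jordan curve in $\PI X$. Then for every $H\in(-1,1)$, $\Gamma$ bounds a properly embedded $H$-plane $\p_H$. Moreover:
\begin{enumerate}
\item $\p_H$ is stable, and minimizing on one side;
\item $\p_H\cap\p_{H'}=\emptyset$ for $H\ne H'$;
\item $\p_H$ is invariant under every isometry of $X$ which preserves each component of $\PI X\sm\Gamma$.
\end{enumerate}
\end{thm}

By volume comparison, \eqref{V} holds if $K\ge-e^{L(r)}$ on $B_r$, where $L\ge0$ is nondecreasing and $\int^\infty e^{-r}L(r)\,dr<\infty$. For example, $K\ge-\exp(e^r/r^{1+\e})$ for large $r$ is enough. The invariance gives the following extension of the result of \cite{C2} on quasi-Fuchsian manifolds.

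\begin{cor}\label{quot}
Let $X$ and $\Gamma$ be as above. Let $\pi$ be a group of isometries which acts freely and properly discontinuously on $X$, and preserves each component of $\PI X\sm\Gamma$. Then $X/\pi$ contains pairwise disjoint embedded $H$-surfaces $\Sigma_H$, $H\in(-1,1)$, whose inclusions are homotopy equivalences. They are closed if $\pi$ is a closed surface group.
\end{cor}

The integral test is sharp, both for volume and for curvature. For example, $K\ge-\exp(e^r/r)$ is not enough.

\begin{thm}\label{sharp}
Let $L:[0,\infty)\to[0,\infty)$ be nondecreasing, with $L(r)\ge r^3$ for large $r$ and $\int^\infty e^{-r}L(r)\,dr=\infty$. There is a Cartan--Hadamard $3$-manifold $X$ with $K\le-1$, and a point $\xi\in\PI X$, such that:
\begin{enumerate}
\item for large $r$, $K\ge-e^{L(r)}$ on $B_r$, and $\log\log\Vol(B_r)\le L(r)$;
\item for every $H\in(-1,1)$, every properly embedded $H$-surface has $\xi$ in its asymptotic boundary.
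\end{enumerate}
In particular, no Jordan curve in $\PI X\sm\{\xi\}$ bounds an $H$-surface.
\end{thm}

The condition $L\ge r^3$ is harmless, as adding $r^3$ to $L$ does not affect the integral test. Our last result explains why Theorem \ref{main} asserts minimization on one side only.

\begin{thm}\label{minim}
{\rm(a)} If $-b^2\le K\le-1$, every Jordan curve in $\PI X$ bounds a properly embedded least area plane.

{\rm(b)} If $0<|H|<1/2$, there is a smooth Jordan curve in $\PI\BH$ which bounds no properly embedded minimizing $H$-plane.
\end{thm}

Part (a) extends the case $H=0$ of \cite{C2}. Part (b) shows that the main theorems of \cite{C1,C2} are not correct as stated when $0<|H|<1/2$. We use no result from those papers. Theorem \ref{main} shows that the embedded planes sought there do exist. After rescaling $\BH$, part (b) also shows that for every $H\neq 0$, the planes of Theorem \ref{main} cannot always be chosen minimizing.

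Section 2 contains the definitions and the standard tools. Section 3 confines $H$-surfaces near infinity, which is the only use of \eqref{V}. Theorem \ref{main} and Corollary \ref{quot} are proved in Section 4, Theorem \ref{sharp} in Section 5, and Theorem \ref{minim} in Section 6. Section 7 has further remarks and open questions.

\section{Preliminaries}

Fix $o\in X$. Let $r=d(o,\cdot)$, and let $B_s$ be the open ball of radius $s$ about $o$. We identify $\PI X$ with the unit sphere $S^2\subset T_oX$, with its angle metric. Let $\theta:\ov X\sm\{o\}\to S^2$ be the direction from $o$, where $\ov X=X\cup\PI X$. For $A\subset S^2$, let $C(A)=\{o\}\cup\theta^{-1}(A)$, and let $A^\e$ be the closed $\e$-neighborhood of $A$. Since $K\le-1$, every distance function $d_q=d(q,\cdot)$ satisfies $\Hess d_q(v,v)\ge|v|^2-\langle v,\nabla d_q\rangle^2$. In particular, $\Delta r\ge2$.

\subsection{$H$-Domains and $H$-Planes}\label{planes}

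A \emph{domain} in an open set $W$ is an open set $F$ whose boundary in $W$ is a smooth embedded surface, with $F$ locally on one side. Let $\nu$ be its outer normal. Its mean curvature is the function $H$ for which the mean curvature vector is $H\nu$, that is, $\dv_{\partial F}\nu=-2H$. If $H$ is constant, $F$ is an \emph{$H$-domain}. These are the critical points of
$$\I_H(F)=\Per(F)+2H\Vol(F).$$

An $H$-domain $F$ is \emph{inward minimizing} in $W$ if $\I_H(F)\le\I_H(F')$ whenever $F'\subset F$ and $F\sm F'\Subset W$. Here both sides are computed in a bounded open set containing $\ov{F\sm F'}$. In this case the second variation of $\I_H$ is nonnegative on functions of one sign. It is unchanged when $u$ is replaced by $|u|$, so $\partial F$ is stable.

Write $S^2\sm\Gamma=\Omega^-\cup\Omega^+$. We say that $\Gamma$ \emph{bounds} a connected, properly embedded surface $\p$ if $\PI\p=\Gamma$ and $\p$ separates $\Omega^-$ from $\Omega^+$. Let $\Delta^\pm$ be the component of $X\sm\p$ adjacent to $\Omega^\pm$. As in \cite{C2}, the sign of $H$ refers to the normal $\nu$ pointing into $\Delta^+$.

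\begin{defn}
Let $\p$ be an $H$-plane bounded by $\Gamma$.
\begin{itemize}
\item $\p$ is \emph{minimizing on one side} if $H\ge0$ and $\Delta^-$ is inward minimizing for $\I_H$, or $H<0$ and $\Delta^+$ is inward minimizing for $\I_{|H|}$.
\item $\p$ is \emph{minimizing} if $\Area(D)\le\Area(D')+2HV$ for every compact disk $D\subset\p$ and every embedded disk $D'$ with $\partial D'=\partial D$. The disks are piecewise smooth, and $V$ is the signed volume between them, counted positively on the side of $D$ to which $\nu$ points.
\end{itemize}
\end{defn}

The definition in \cite{C2} allows all parametrized disks as competitors, so it implies ours. A \emph{least area plane} is one whose compact subdisks have least area among all disks with the same boundary.

\subsection{Standard Tools}

\begin{lem}[Maximum Principle]\label{mp}
{\rm(a)} Suppose that $f$ has a local maximum at an interior point of a surface with $|H|\le H_0$, and that $\nabla f\ne0$ there. Then $\dv(\nabla f/|\nabla f|)\le2H_0$ at that point.

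{\rm(b)} Let $F\subset F'$ be an $H$-domain and an $H'$-domain with a common boundary point. Then $H\le H'$. If $H=H'$, the boundaries agree near that point.
\end{lem}

For sets of finite perimeter, we use compactness, lower semicontinuity, and the inequality
$$\Per(E\cap E')+\Per(E\cup E')\le\Per(E)+\Per(E').$$
We also use regularity \cite{Ma,Mo}. A set $E$ which minimizes $\I_H$ under all compactly supported changes in an open subset of a $3$-manifold is, up to a null set, an $H$-domain there. Moreover, $\Vol(E\cap B(x,s))\ge cs^3$ for $x\in\ov E$ and small $s$, with constants depending only on $H$ and the local geometry.

Next, suppose that $Y\subset E\cap\{f>t\}$ has finite perimeter and volume. Suppose also that the common boundary of $Y$ and $E\sm Y$ lies in $\{f=t\}$, up to zero area. The divergence theorem for $Z=\nabla f/|\nabla f|$ gives
\begin{equation}\label{cut}
\Per(E)-\Per(E\sm Y)\ge\int_Y\dv Z .
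\end{equation}
In a complete manifold, $Y$ may be unbounded, provided that $\dv Z$ is bounded on $Y$. This follows by using cutoff functions with bounded gradient.

\begin{lem}[Compactness]\label{cpt}
Let $F_i$ be inward minimizing $H_i$-domains in open sets $W_i\subset X$ increasing to $W$, where $0<H_i\to H$. After passing to a subsequence, $\partial F_i$ converges smoothly to a surface $\Sigma$ properly embedded in $W$, and $F_i$ converges to a union $F$ of components of $W\sm\Sigma$. On each component of $\Sigma$, either the multiplicity is one, or $H=0$, the multiplicity is two, and $F$ lies on both sides. If the second case does not occur, $F$ is an inward minimizing $H$-domain.
\end{lem}

\begin{proof}
Removing a ball $B$ from $F_i$ shows that $\Area(\partial F_i\cap B)\le\Area(\partial B)$. Two-sided stable $H$-surfaces have second fundamental form bounded in terms of the distance to their boundary and the local ambient curvature \cite{RST}. So near any point $x$, a subsequence of $\partial F_i$ consists of a fixed number of smoothly converging sheets.

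The limit sheets through $x$ are tangent at $x$ and ordered. The slabs between the approximating sheets lie alternately inside and outside $F_i$. Suppose that one of them lies inside. Deleting it over a disk of radius $s$ about $x$ saves, in the limit, area $2\pi s^2+o(s^2)$ at a cost of $O(s^3)$. This contradicts inward minimality.

Hence at most two sheets pass through $x$, and if there are two, the slab between them is outside $F_i$. In that case Lemma \ref{mp}(b) gives $H\le-H$, so $H=0$ and the two sheets agree. Finally, when the multiplicity is one, diffeomorphisms converging to the identity carry competitors for $F$ to competitors for $F_i$. So $F$ is inward minimizing.
\end{proof}

\section{Confinement of $H$-Surfaces}

The following lemma takes the place of the convex hull property. We widen a cone by summable amounts, as Anderson did in \cite{A2}. The barrier at each step is a soft minimum of distance functions, which needs no lower curvature bound. The double logarithm has a precedent in Bowditch's $\log\log n$ estimate for the convex hull of $n$ points in pinched curvature \cite{Bow}.

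\begin{lem}[Confinement]\label{conf}
Assume \eqref{V}, and fix $H_0\in[0,1)$. For every $\e>0$ there is $R(\e)$ with the following property. Let $A\subset S^2$ be closed and nonempty. Let $\Sigma\subset X$ be an embedded surface without boundary, with $|H|\le H_0$, whose closure in $\ov X$ satisfies $\ov\Sigma\sm\Sigma\subset C(A)$. Then $\Sigma\subset B_{R(\e)}\cup C(A^\e)$.
\end{lem}

\begin{proof}
For integers $\rho\ge4$, set
$$\beta(\rho)=\log\big(2\Vol(B_{\rho+1})\big)\ge1,\qquad m(\rho)=3\rho+\frac12\log\frac{32\beta(\rho)}{1-H_0}.$$
For an integer $k\ge m(4)$, let $\rho_k$ be the largest $\rho$ with $m(\rho)\le k$, and let $\alpha_k=e^{4-\rho_k}$. At most $m(\rho+1)$ integers $k$ have $\rho_k=\rho$. So \eqref{V} gives
$$\sum_k\alpha_k\le\sum_\rho e^{4-\rho}\,m(\rho+1)<\infty .$$
Choose an integer $R(\e)\ge m(4)$ with $\sum_{k\ge R(\e)}\alpha_k\le\e/2$. Let $A_k$ be the closed neighborhood of $A$ of radius $\e/2+\sum_{j\ge k}\alpha_j$. It suffices to prove
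\begin{equation}\label{ind}
\Sigma\sm B_k\subset C(A_k)\qquad\text{for all }k\ge R(\e).
\end{equation}
This holds for large $k$, since $\PI\Sigma\subset A$. We assume it for $k+1$ and prove it for $k$.

Write $\rho=\rho_k$ and $\beta=\beta(\rho)$. Let $Q$ be a maximal $1$-separated subset of $C(A_{k+1})\cap\partial B_\rho$. Balls of radius $1/2$ have volume at least $\pi/6$, so $\#Q\le e^\beta$. Define
$$\Phi=-\frac1\beta\log\sum_{q\in Q}e^{-\beta d_q}.$$
Then $d(\cdot,Q)-1\le\Phi\le d(\cdot,Q)\le r+\rho$. In particular,
\begin{equation}\label{in}
\Phi\le r-\rho+1\qquad\text{on }C(A_{k+1})\sm B_\rho .
\end{equation}

Suppose that $x\in\Sigma\sm B_k$ and $\theta(x)\notin A_k$. By the inductive hypothesis, $r(x)<k+1$. The angle at $o$ between $x$ and any $q\in Q$ is at least $\alpha_k$. Comparison with the hyperbolic law of cosines gives
$$e^{d(x,q)}\ge2\sinh r(x)\,\sinh\rho\,\sin^2(\alpha_k/2)\ge e^{r(x)+\rho-4}\alpha_k^2=e^{r(x)-\rho+4}.$$
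Hence $\Phi(x)\ge k-\rho+3$.

Let $y$ maximize $\Phi$ on the compact set $\ov\Sigma\cap\ov B_{k+1}$. As $\Phi\le r+\rho$ and $k\ge m(\rho)$,
\begin{equation}\label{far}
r(y)\ge k-2\rho+3>\rho+\frac12\log\frac{32\beta}{1-H_0}.
\end{equation}
By \eqref{in}, $y\notin C(A_{k+1})$. Therefore $y\in\Sigma$ and $r(y)<k+1$, so $y$ is an interior maximum of $\Phi|_\Sigma$.

Put $w_q=e^{-\beta(d_q-\Phi)}$. Then $\sum w_q=1$ and $\nabla\Phi=\sum w_q\nabla d_q$. By comparison, the angle at $y$ between $\nabla d_q$ and $\nabla r$ is acute, with sine at most $\sinh\rho/\sinh r\le e^{\rho-r}$. Thus $|\nabla d_q-\nabla r|\le2e^{\rho-r}$, and so $|\nabla d_q-\nabla\Phi|\le4e^{\rho-r}$.

A unit vector $v\in T_y\Sigma$ is orthogonal to $\nabla\Phi$. Hence $\langle v,\nabla d_q\rangle^2\le16e^{2(\rho-r)}$, and \eqref{far} gives
$$\Hess\Phi(v,v)=\sum_q w_q\big(\Hess d_q(v,v)-\beta\langle v,\nabla d_q\rangle^2\big)\ge1-32\beta e^{2(\rho-r)}>H_0 .$$
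Since $|\nabla\Phi|\le1$, we get $\Delta_\Sigma\Phi(y)>0$. This contradiction proves \eqref{ind}.
\end{proof}

\section{Existence of Embedded $H$-Planes}

In this section we prove Theorem \ref{main}. Exchanging $\Omega^+$ and $\Omega^-$ reverses the sign of $H$, so we assume $H\ge0$. We exhaust $\Omega^-$ by disks, as in \cite{C2,HLS}. However, we do not minimize among disks. We construct the smallest solution adjacent to $\Omega^-$, and determine its topology by minimizing in a covering space. This use of covers is in the spirit of \cite{MY} and of the topological censorship argument of \cite{EGP}.

Fix $H_0\in(H,1)$ and a strictly decreasing sequence $H_n\to H$ with $H_1\le H_0$. Exhaust $\Omega^-$ by smooth closed disks with $D_n\subset\operatorname{int}D_{n+1}$. Put $A_n=S^2\sm\operatorname{int}D_{n+1}$. Choose $\e_n>0$ and a connected open neighborhood $O_n$ of $D_n$ which is disjoint from $A_n^{\e_n}$. Set
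$$V_n=\{x\in X: r(x)>R(\e_n),\ \theta(x)\in O_n\}.$$
Choose $R_n>R(\e_n)$ strictly increasing to infinity, and let $\wh D_n=C(D_n)\cap\partial B_{R_n}$. Thus $\wh D_n\subset V_n$.

An \emph{$n$-barrier} is an open set $U\supset\wh D_n$ which, in a neighborhood of $\ov B_{R_n}$, is a domain with mean curvature less than $H_n$. For example, $X$ is an $n$-barrier.

\begin{lem}\label{cover}
Let $U_1,\dots,U_k$ be $n$-barriers, and let $U$ be the component of their intersection containing $\wh D_n$. There is an inward minimizing $H_n$-domain $E\subset U\cap B_{R_n}$ in $B_{R_n}$ such that:
\begin{enumerate}
\item $E$ contains all points of $B_{R_n}$ near the interior of $\wh D_n$, and no points near $\partial B_{R_n}\sm\wh D_n$;
\item $E\sm\ov B_s$ is connected for almost every $s\in(0,R_n)$;
\item every loop in $E$ is contractible in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $R=R_n$, $B=B_R$, $D=\wh D_n$ and $h=H_n>0$. Let $d_j$ be the distance to $X\sm U_j$. Choose $t>0$ so small that $d_j>3t$ on $D$, and that $d_j$ is smooth with $\dv(-\nabla d_j)>-2h$ on $\ov B\cap\{0<d_j\le3t\}$. The set
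$$N=\{x\in U\cap\ov B: d_j(x)\ge t\text{ for all }j\}$$
is compact. Let $T=C(D_n)\cap\{R\le r<R+\tau\}$ be an outer collar of $D$, so thin that all $d_j>3t$ on $\ov T$.

Make the metric of $U$ complete by changing it away from $N\cup\ov T$. Let $p:\wt U\to U$ be the universal cover. Fix a lift $\wt T$ of $T$, and let $\wt D\subset\wt T$ be the lift of $D$. Among measurable sets $\wt E\subset p^{-1}(N\cap B)$, minimize
$$J(\wt E)=\Per(\wt E\cup\wt T)+2h\Vol(\wt E).$$
A minimizer $\wt E$ exists by local compactness and lower semicontinuity. It has finite perimeter and finite volume.

\claim{Step 1:} Regularity and boundary behavior.

Apply \eqref{cut} with $f=-d_j\circ p$. It shows that deleting the part of $\wt E$ where $d_j<2t$ decreases $J$, unless that part is null. Thus the constraints $d_j\ge t$ are inactive, and we may take $\wt E$ to be an $h$-domain in $p^{-1}(B)$.

Let $x\in(N\cap\partial B)\sm\partial D$. Let $f=r+\eta\chi$, where $\chi\ge0$ is a bump function supported near $x$ with $\chi(x)>0$. For small $\eta>0$ we have $\dv(\nabla f/|\nabla f|)>2h$ on the small lens $\Lambda=B\cap\{f>R\}$. Consider a lift of $\Lambda$. If it is not adjacent to $\wt D$, then \eqref{cut} shows that $\wt E$ misses it. If it is adjacent to $\wt D$, then \eqref{cut}, applied to the complement of $\wt E\cup\wt T$, shows that $\wt E$ contains it.

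\claim{Step 2:} $\wt E$ is disjoint from its translates.

Let $\gamma\ne1$ be a deck transformation. Apply the inequality
$$\Per(Y\sm Y')+\Per(Y'\sm Y)\le\Per(Y)+\Per(Y')$$
to $Y=\wt E\cup\wt T$ and $Y'=\gamma Y$. Since $\wt T\cap\gamma\wt T=\emptyset$, we obtain
$$J(\wt E\sm\gamma\wt E)+J(\wt E\sm\gamma^{-1}\wt E)\le2J(\wt E)-4h\Vol(\wt E\cap\gamma\wt E).$$
By minimality, the open sets $\wt E$ and $\gamma\wt E$ are disjoint. Their boundaries are also disjoint in $p^{-1}(B)$, since otherwise Lemma \ref{mp}(b) would give $h\le-h$.

\claim{Step 3:} Projection.

The lower volume bound is uniform over compact subsets of $B$, and $\Vol(\wt E)<\infty$. So the part of the closure of $\wt E$ lying over such a subset is compact. By Step 2, $p$ embeds the closure of $\wt E$ in $p^{-1}(B)$ properly into $B$. Therefore $E=p(\wt E)$ is an $h$-domain in $B$. Inward competitors for $E$ lift to competitors for $\wt E$, so $E$ is inward minimizing. Step 1 gives (1). Loops in $E$ lift to loops in $\wt U$, which gives (3).

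Let $\partial B_s$ be transverse to $\partial E$. By (1), one component of $E\sm\ov B_s$ contains the points near the interior of $D$. The closure of any other component meets $\partial B$ only in $\partial D$. By \eqref{cut} with $f=r$, deleting the lift of such a component would decrease $J$. This proves (2).
\end{proof}

For such an $E$, the closure of $\partial E\cap B_{R_n}$ meets $\partial B_{R_n}$ only in $\partial\wh D_n$. If $m<n$, then $\partial D_n\subset A_m$, so this surface misses $V_m$ by Lemma \ref{conf}. As $V_m\cap B_{R_n}$ is connected, (1) gives
\begin{equation}\label{contain}
V_m\cap B_{R_n}\subset E\qquad\text{for }m<n .
\end{equation}
In particular, $E$ is an $m$-barrier for every $m<n$. Similarly, apply Lemma \ref{conf} with $A=\ov{\Omega^-}$. It shows that each point of $\Omega^+$ has a truncated cone neighborhood, independent of $n$ and $E$, which is disjoint from $E$.

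\begin{proof}[Proof of Theorem \ref{main}]
By the Lindel\"of property, there are $n$-barriers $U_1,U_2,\dots$ whose closures have the same intersection as the closures of all $n$-barriers. Apply Lemma \ref{cover} to $U_1,\dots,U_k$, and let $k\to\infty$. Since $H_n>0$, Lemma \ref{cpt} gives an inward minimizing $H_n$-domain $F_n$ in $B_{R_n}$ which satisfies \eqref{contain}. It lies in the closure of every $n$-barrier. Being open, \emph{$F_n$ lies in every $n$-barrier.}

Now $F_{n+1}$ is an $n$-barrier, so $F_n\subset F_{n+1}$. Let $E_n$ be given by Lemma \ref{cover} for the single $n$-barrier $F_{n+1}$. As $E_n$ is an $(n-1)$-barrier,
$$F_{n-1}\subset E_n\subset F_{n+1},$$
and loops in $E_n$ are contractible in $F_{n+1}$. Let $F=\bigcup F_n=\bigcup E_n$. By Lemma \ref{cover}(2), $F\sm\ov B_s$ is connected for almost every $s>0$. Hence $F$ is connected, and it is simply connected by Lemma \ref{cover}(3). It contains every $V_n$, and it misses a neighborhood of $\Omega^+$.

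\claim{Claim 1:} $F$ is an inward minimizing $H$-domain in $X$.

Apply Lemma \ref{cpt} to the increasing sequence $F_n$. The limit set is $F$. A component of the limit surface is properly embedded in $X\cong\mathbb R^3$, so it separates $X$. The connected set $F$ is disjoint from it, and hence cannot lie on both sides. So the multiplicity is one, and Claim 1 follows.

\claim{Claim 2:} Every component of $\partial F$ is a plane.

No component is compact, by Lemma \ref{mp}(a) with $f=r$. Suppose that one is not a plane. Then it contains a simple closed curve $c$, and a closed curve or proper line $\ell$, which cross exactly once. Push $c$ off to curves $c^-\subset F$ and $c^+\subset X\sm\ov F$. Their linking numbers with $\ell$, modulo $2$, are different. Since $c^-$ is contractible in $F$, it does not link $\ell$. So $c^+$ does.

Push $\ell$ into $F$. If it is a line, take $s$ with $c^+\subset B_s$, and close up a long segment of it inside the connected set $F\sm\ov B_s$. In either case we obtain a loop in $F$ which links $c^+$. This is impossible, as $F$ is simply connected. Claim 2 follows.

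\medskip
Let $\Delta^+$ be the component of $X\sm\ov F$ adjacent to $\Omega^+$. Its boundary is connected, because $F$ is connected and each component of $\partial F$ separates $X$. So $\p_H=\partial\Delta^+$ is a properly embedded stable $H$-plane. It separates $\Omega^-$ from $\Omega^+$, and accumulates on neither of them. Hence $\PI\p_H=\Gamma$. Its other side $\Delta^-$ contains $F$.

\claim{Claim 3:} $\Delta^-$ is inward minimizing.

Let $F'\subset\Delta^-$ be a competitor. We have
$$\I_H(F'\cap F)+\I_H(F'\cup F)\le\I_H(F')+\I_H(F).$$
So Claim 1 gives $\I_H(F')\ge\I_H(F'\cup F)$. The set $Y=\Delta^-\sm(F'\cup F)$ is bounded. It lies in the closures of the components of $X\sm\ov F$ other than $\Delta^+$, so it has positive distance from $\p_H$. Therefore
$$\I_H(F'\cup F)-\I_H(\Delta^-)=\Per(Y)-2H\Vol(Y)\ge\int_Y(\Delta r-2H)\ge0 .$$
Claim 3 follows, and (1) is proved.

\claim{Claim 4:} If $\Gamma$ bounds an $H'$-surface $S$ with $-1<H'\le H$, then $\Delta^-\subset\Delta^-_S$.

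Suppose first that $|H'|\le H_0$. By Lemma \ref{conf}, $S$ misses $V_n$, so $V_n\subset\Delta_S^-$. Thus $\Delta^-_S$ is an $n$-barrier for every $n$, and $F\subset\Delta^-_S$. The connected open set $\Delta^+_S$ then misses $\ov F$, so it lies in $\Delta^+$. This proves the claim when $|H'|\le H_0$. The case $H'=H$ shows that $\p_H$ is independent of all choices, including $H_0$. So we may always take $H_0\ge|H'|$. Claim 4 follows.

\medskip
Let $\phi$ be an isometry preserving $\Omega^+$ and $\Omega^-$. Applying Claim 4 to $\phi(\p_H)$ and $\phi^{-1}(\p_H)$ gives (3). For (2), let $H'<H$. If $H\ge0$, apply Claim 4 to $\p_{H'}$, and then Lemma \ref{mp}(b). If $H<0$, do the same with $\Omega^+$ and $\Omega^-$ exchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quot}]
Take $\Sigma_H=\p_H/\pi$. Both $\p_H$ and $X$ are contractible, so the inclusion is a homotopy equivalence. A noncompact surface has free fundamental group, which gives the last assertion.
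\end{proof}

\section{Sharpness of the Growth Condition}

In this section we prove Theorem \ref{sharp}. Like the examples of \cite{An,Bor}, our manifold is a warped product. It is the half-space $\{(x,y,z):z>0\}$ with the metric
$$g=\frac{dx^2+G(x,z)^2dy^2+dz^2}{z^2},\qquad G\ge1 .$$
This metric dominates the hyperbolic metric, so it is complete. Let $\mu_1,\mu_2$ be the eigenvalues of the Euclidean matrix
$$\mathcal M=D^2G-(G_z/z)\,\mathrm{Id}.$$
The Hessian of the warping function $G/z$ on the hyperbolic $(x,z)$-plane is $(G/z^3)\,\mathrm{Id}+\mathcal M/z$. So the sectional curvatures lie between the extremes of the three numbers $-1$ and $-1-z^2\mu_i/G$.

\subsection{The Metric}

Set
$$\ell_k=\frac{L(k)}{10}+k^2,\quad \lambda_k=e^{\ell_k},\quad p_k=e^{-k},\quad z_k=e^{-\ell_k/3},$$
$$\delta_k=\min\Big\{1,\ \frac{p_k(\ell_k-\ell_{k-1})}{200}\Big\}.$$
Then $\ell_k-\ell_{k-1}\ge2k-1$. The hypothesis gives $\sum p_k\ell_k=\infty$, and summation by parts gives $\sum\delta_k=\infty$.

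We choose blocks of integers $[m_j,n_j]$, $j\ge1$, inductively. Take $m_1$ large. Given $m_j$, put $b_{m_j}=-j$ and $b_{k+1}=b_k+\delta_k$, and let $n_j$ be the first index with $b_{n_j+1}\ge j$. Then take $m_{j+1}>n_j+1$ with $p_{m_{j+1}}\le z_{n_j}$. Note that $|b_k|\le j+1\le k$ for $m_j\le k\le n_j+1$.

Let $\varphi(\tau)=e^{-2/\tau}$ for $\tau>0$, and $\varphi(\tau)=0$ otherwise. It is nondecreasing and convex for $\tau\le1$. For $k$ in a block, put $a_k=b_k-p_k$ and
$$G_k(x,z)=\int_{a_k}^\infty e^{\lambda_k(c-a_k)}\varphi(\tau)\,dc,\qquad \tau=1-\frac{(x-c)^2+z^2}{p_k^2}.$$
For other $k$, put $G_k=0$. Each $G_k$ vanishes where $z\ge p_k$ or $x\le b_k-2p_k$. Hence $G=1+\sum G_k$ is smooth, and $G=1$ for $z\ge1$. Clearly $\partial_zG_k\le0$. The substitution $c=x+s$ shows that $\partial_xG_k\ge\lambda_kG_k$.

Since $D^2\tau=(\tau_z/z)\,\mathrm{Id}$, we have
$$\mathcal M=\sum_k\int_{a_k}^\infty e^{\lambda_k(c-a_k)}\varphi''(\tau)\,d\tau\otimes d\tau\;dc\ \ge0 .$$
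So $K\le-1$.

Take $o=(0,0,1)$. On $B_r$ we have $z>e^{-r}$ and $|x|<e^r$, so only indices $k<r$ contribute. For large $r$, on the support of the integrands,
$$\lambda_k(c-a_k)\le\Lambda:=2e^{L(r)/10+r^2+r}\qquad\text{and}\qquad z^2|d\tau|^2\le4 .$$
Considering $\tau\ge1/\Lambda$ and $\tau<1/\Lambda$ separately gives
$$\varphi''\le4\tau^{-4}\varphi\le4\Lambda^4(\varphi+e^{-2\Lambda}).$$
Therefore $z^2\|\mathcal M\|\le16\Lambda^4\sum(G_k+2p_k)\le32\Lambda^4G$. As $L(r)\ge r^3$, this gives $K\ge-e^{L(r)}$ on $B_r$ for large $r$. The volume bound follows by comparison, and part (1) of Theorem \ref{sharp} is proved.

\begin{lem}\label{drift}
Let $k$ be a large index in a block. On the rectangle $z_k\le z\le z_{k-1}$, $b_k\le x\le b_{k+1}+p_{k+2}$, we have
$$G_x+\frac{p_{k+1}}{8z}\,G_z\ge\frac{\lambda_k}{4}\,G .$$
\end{lem}

\begin{proof}
The terms $G_i$ with $i\ge k+2$ vanish on the rectangle. In the same block, this is because $\delta_{k+1}\ge3p_{k+2}$. In later blocks, it is because $p_i\le z_k$.

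Let $i\le k+1$ be in a block. Then $z\le p_i/2$, and
$$\partial_xG_i+\frac{p_i}{4z}\partial_zG_i=\frac2{p_i^2}\int_{a_i}^\infty e^{\lambda_i(c-a_i)}\varphi'(\tau)\Big(c-x-\frac{p_i}4\Big)\,dc .$$
We claim that this is nonnegative. The integrand changes sign once, from negative to positive, so it suffices to treat the integral over the whole line. That integral is a positive multiple of
$$\int e^{\lambda_ip_is}\,\varphi'(1-s^2-z^2/p_i^2)\,(s-\tfrac14)\,ds .$$
Its negative part is $O(e^{\lambda_ip_i/4})$. The interval $[\frac12,\frac34]$ contributes at least a fixed positive multiple of $e^{\lambda_ip_i/2}$. As $m_1$ is large, so is $\lambda_ip_i$, and the claim follows. Consequently,
$$\partial_xG_i+\frac{p_{k+1}}{8z}\partial_zG_i\ge\frac12\partial_xG_i\ge\frac{\lambda_i}2G_i .$$

On the rectangle, $G_k\ge\frac12p_ke^{\lambda_kp_k-4}$, while $1+\sum_{i<k}G_i\le3e^{3k\lambda_{k-1}}$. Since $\lambda_kp_k\ge e^{k-1}\lambda_{k-1}$, we get $G\le2(G_k+G_{k+1})$ for large $k$. Summing over $i$ proves the lemma.
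\end{proof}

\subsection{Nonexistence}

The upward vertical rays are mutually asymptotic geodesics. Let $\xi$ be their endpoint. If points $q_i$ leave every Euclidean bounded set, the vertical rays from $q_i$ leave every ball about $o$. Since $K\le-1$, this implies $q_i\to\xi$.

Suppose that $\Sigma$ is a properly embedded $H$-surface with $|H|<1$ and $\xi\notin\PI\Sigma$. Then $\Sigma$ is bounded in the Euclidean sense, and $\Sigma\cap\{z\ge c\}$ is compact for every $c>0$. Choose $\kappa$ with $\kappa/\sqrt{1+\kappa^2}>|H|$, and let $f=x-\kappa z$.

\claim{Claim:} Let $k$ be a large index in a block. If $f\le b_{k+1}$ on $\Sigma\cap\{z\ge z_k\}$, then $f\le b_k$ on $\Sigma\cap\{z\ge z_{k-1}\}$.

By the definition of $\delta_k$, there is a smooth function $s(u)$ with
$$s=0\text{ for }u\le\ell_{k-1}/3,\quad s(\ell_k/3)=\delta_k,\quad 0\le s'\le p_{k+1}/8,\quad |s''|\le1 .$$
Put $\psi=f-s(\log(1/z))$ and $\sigma=\psi_z=-\kappa+s'/z$. A direct computation gives, for $Z=\nabla\psi/|\nabla\psi|$,
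\begin{equation}\label{divZ}
\sqrt{1+\sigma^2}\,\dv Z=\frac{z(G_x+\sigma G_z)}G-2\sigma+\frac{z\sigma_z}{1+\sigma^2}.
\end{equation}

If the claim fails, the maximum of $\psi$ on $\Sigma\cap\{z\ge z_k\}$ exceeds $b_k$. On $\Sigma\cap\{z=z_k\}$ we have $\psi\le b_{k+1}-\delta_k=b_k$. So the maximum is interior, and $\dv Z\le2|H|$ there by Lemma \ref{mp}(a).

If $z\ge z_{k-1}$ at that point, then $\sigma=-\kappa$ and $\sigma_z=0$. Since $G_x\ge0\ge G_z$, \eqref{divZ} gives $\dv Z\ge2\kappa/\sqrt{1+\kappa^2}>2|H|$, a contradiction.

Otherwise, the point lies in the rectangle of Lemma \ref{drift}, because $b_k<f\le b_{k+1}$ and $\kappa z_{k-1}\le p_{k+2}$. There $\sigma\le p_{k+1}/(8z)$ and $|z\sigma_z|\le2/z$. So the right side of \eqref{divZ} is at least $\lambda_kz/4-4/z$. On the other hand, $\sqrt{1+\sigma^2}\le(2+\kappa)/z$. As $\lambda_kz^2\ge\lambda_k^{1/3}$, we get $\dv Z>2$ for large $k$, again a contradiction. The claim follows.

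\medskip
For large $j$, we have $f\le j\le b_{n_j+1}$ on all of $\Sigma$. Apply the claim for $k=n_j,n_j-1,\dots,m_j$. We obtain $f\le-j$ on $\Sigma\cap\{z\ge z_{m_j-1}\}$. Letting $j\to\infty$ shows that $\Sigma$ is empty. This completes the proof of Theorem \ref{sharp}. \qed

\section{Minimizing $H$-Planes}

\subsection{Least Area Planes}

Here we prove Theorem \ref{minim}(a). In pinched curvature, the closed convex hull $CH(Q)$ of a closed set $Q\subset\ov X$ satisfies $CH(Q)\cap\PI X=Q\cap\PI X$. It also depends continuously on $Q$ in the Hausdorff topology of $\ov X$ \cite{A2,Bow}. A compact minimal surface lies in the convex hull of its boundary.

For an open set $V\subset\ov X$, let $V^*=X\sm CH(\ov X\sm V)$. This is an open subset of $V$ which contains all points of $X$ near $V\cap\PI X$.

Choose smooth embeddings $\gamma_n:S^1\to\partial B_n$ converging uniformly in $\ov X$ to a parametrization of $\Gamma$. By Meeks and Yau \cite{MY}, $\gamma_n$ bounds an embedded least area disk $D_n$. For almost every $s<n$, the components of $D_n\cap B_s$ are disks, by Lemma \ref{mp}(a). So each has area at most $\Area(\partial B_s)$.

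By the curvature estimates, a subsequence of $D_n$ converges to a minimal lamination $\mathcal L\subset CH(\Gamma)$ with complete leaves \cite{Ga,CM}. If $q_n\in D_n$ tends to $q$, then any compact disk containing $q$ in its leaf is a smooth limit of normal graphs in $D_n$ through $q_n$. Let $S$ be a leaf.

\claim{Claim 1:} The components of $S\cap\ov B_s$ are compact.

A noncompact component would contain arbitrarily many points which are far apart in $S$. Join disks of a fixed small radius about them by thin strips. This gives a disk of arbitrarily large area in $S\cap B_{s+1}$. Its approximating graph lies in a single component of $D_n\cap B_{s+2}$, contradicting the area bound.

\claim{Claim 2:} $S$ contains an embedded tripod whose legs converge to three distinct points of $\Gamma$.

By Claim 1, each point of $S$ lies in $CH(\ov S\cap\partial B_s)$ for all large $s$. By continuity of the hull, $S\subset CH(\PI S)$. The hull of two points is a geodesic, so $\PI S$ has at least three points.

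By Claim 1 and the convex hull property, every component of $S\cap V^*$ is unbounded. Start at a point of $S\cap V^*$, where $V$ is a small neighborhood of a point of $\PI S$. Within its component, we can reach $V_1^*$, where $V_1$ is a much smaller neighborhood of an asymptotic point of that component. Repeating this, with summable diameters in $\ov X$, gives a path in $S$ converging to a point of $\Gamma$ as near as we wish to the original one. Three such paths, joined in $S$, give the tripod.

\claim{Claim 3:} Two different local sheets of $D_n$ cannot converge to the same point of $S$.

Choose neighborhoods $V_1,V_2,V_3$ of the ends of the tripod, with disjoint closures, such that $\ov V_j$ misses the other two legs. Take them so small that, for large $n$, the sets $\gamma_n^{-1}(V_j)$ lie in disjoint closed arcs $I_j\subset S^1$. Cut the $j$-th leg at a point of $V_j^*$. Two sheets as in the claim would give two disjoint nearby copies of this compact tripod in $D_n$.

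By the convex hull property, every component of $D_n\cap V_j^*$ reaches $\gamma_n(I_j)$. So we can join the tips of both $j$-th legs to $\gamma_n(I_j)$ by paths in $D_n\cap V_j^*$. Let $Y_j$ be the union of these two paths and $\gamma_n(I_j)$. The sets $Y_j$ are connected and disjoint. Stop each $j$-th leg when it first meets $Y_j$, and cap off $D_n$ to a sphere. The two tripods and the cap are now each adjacent to $Y_1$, $Y_2$ and $Y_3$. This gives a $K_{3,3}$ minor in the sphere, which is impossible.

\medskip
By Claim 3, $\mathcal L$ is a properly embedded surface and the convergence has multiplicity one. Take a proper line from $\Omega^-$ to $\Omega^+$, radial near infinity and transverse to $\mathcal L$. For large $n$, it meets $D_n$ an odd number of times, all in a fixed compact set. So some component $\p$ of $\mathcal L$ meets it an odd number of times, and $\Gamma$ bounds $\p$. For almost every $s$, the components of $\p\cap\ov B_s$ are smooth limits of disks. Hence $\p$ is a plane. Its compact subdisks are smooth limits of least area disks, so they have least area. \qed

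\subsection{A Curve Bounding No Minimizing $H$-Plane}

Here we prove Theorem \ref{minim}(b). The curve will force every embedded $H$-plane to contain a pair of nearly parallel walls, and these walls cost too much area. By symmetry, assume $0<H<1/2$. We work in the upper half-space, and put $\kappa=H/\sqrt{1-H^2}<1$.

A round disk $D\subset\PI\BH$ is the asymptotic boundary of two regions $\mathcal C^-(D)\subset\mathcal C^+(D)$ cut off by spherical caps of mean curvature $H$. The mean curvature vector points out of $\mathcal C^-(D)$ and into $\mathcal C^+(D)$. If $D\subset\mathbb R^2$ has center $c$ and radius $\rho$, then $\mathcal C^\pm(D)$ is the part in $\{z>0\}$ of the Euclidean ball with center $(c,\pm\kappa\rho)$ and radius $\rho\sqrt{1+\kappa^2}$. Growing caps from a point and applying Lemma \ref{mp}(b) shows that, for any $H$-plane bounded by any $\Gamma$,
\begin{equation}\label{caps}
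D\subset\Omega^\pm\quad\Longrightarrow\quad\mathcal C^\pm(D)\subset\Delta^\pm .
\end{equation}

Choose $a$ with $a\sqrt{1+\kappa^2}>a+2$, so that also $\kappa a>2$. Let $D_1,D_2$ be the closed disks of radius $a$ centered at $(\pm(a+2),0)$. Let $\e_0$ be small, and put $w=\e_0^2$. Let $\Omega^+$ be a smooth Jordan domain which contains
$$D_1\cup D_2\cup\big([-2,2]\times\{0\}\big)$$
and whose closure lies in the open $w$-neighborhood of this set. Let $\Gamma=\partial\Omega^+$, and suppose that $\Gamma$ bounds a minimizing $H$-plane $\p$. All implied constants below depend only on $H$ and $a$.

We draw three consequences from \eqref{caps}.
\begin{itemize}
\item[(i)] The complement of a fixed Euclidean ball $\mathbf B$, centered on the $z$-axis, lies in $\Delta^-$.
\item[(ii)] If $|x|\le1$, $z\le\frac1{10}$ and $|y|>b(z)$, then $(x,y,z)\in\Delta^-$, where
$$b(z)=w+\tfrac12-\sqrt{\tfrac14-\kappa z-z^2}=w+\kappa z+O(z^2).$$
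Here we use the disks of radius $\frac12$ centered at $(x,y_0)$, with $|y_0|\ge w+\frac12$.
\item[(iii)] $\Delta^+$ contains the proper line $\lambda$ which rises from the center of $D_1$ to height $\kappa a$, runs horizontally, and descends to the center of $D_2$. This holds because $\mathcal C^+(D_1)$ and $\mathcal C^+(D_2)$ overlap.
\end{itemize}

\claim{Step 1:} Every line parallel to the $y$-axis with $|x|\le1$ and $0<z\le\frac1{10}$ meets $\Delta^+$.

Suppose that one does not. Close up a long segment of it by a horizontal semicircle outside $\mathbf B$. We get a loop in $\ov{\Delta^-}$ which links $\lambda$ once. But $\p$ is a properly embedded plane, so $\ov{\Delta^-}$ is simply connected by van Kampen's theorem. This is a contradiction.

\claim{Step 2:} The comparison disks.

Choose $\delta\in[\frac12,\frac34]$ and $\e\in[\e_0,2\e_0]$ so that $\p$ is transverse to the faces and edges of
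$$S=\{z>\e,\ |x|<\delta+z\}.$$
By (i), $\p\cap\ov S$ is compact. The functions $\pm x-z$ and $-z$ have $\dv(\nabla f/|\nabla f|)$ equal to $\sqrt2$ and $2$, respectively. So they have no local maximum on $\p$. Hence any disk in $\p$ bounded by a curve of $\p\cap\partial S$ has its interior in $S$. It follows that $\p\cap\ov S$ is a finite union of disjoint disks.

The unbounded component of $S\sm\p$ lies in $\Delta^-$. Let $W$ be the closure of its complement in $S$. Each component $W_i$ of $W$ is bounded by a disk $P_i\subset\p$ and a disk $P_i'\subset\partial S$, and $\nu$ points into $W_i$ along $P_i$. Let $P=\bigcup P_i$ and $P'=\bigcup P_i'$. Comparing each $P_i$ with the embedded disk $P'_i$ gives
\begin{equation}\label{compare}
\Area(P)\le\Area(P')+2H\Vol(W).
\end{equation}

\claim{Step 3:} The area estimates.

A point of $S$ covered by (i) or (ii) is joined to infinity by a ray in $S\cap\Delta^-$ parallel to the $y$-axis. So $W\subset\ov{\mathbf B}$, and $|y|\le b(z)$ on $W\cap\{z\le\frac1{10}\}$. The bottom face of $S$ therefore contributes at most $4(\delta+\e)b(\e)/\e^2$ to $\Area(P')$, and the sides contribute $O(\log(1/\e))$. Thus
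\begin{equation}\label{upper}
\Area(P')\le\frac{4\delta\kappa}\e+O\big(\log(1/\e)\big).
\end{equation}

Let $n$ be the outer Euclidean unit normal of $W$, and let $dA$ be the hyperbolic area element. Since $\Delta^+\cap S\subset W$, Step 1 shows that each line parallel to the $y$-axis with $|x|\le\delta$ and $\e<z<\frac1{10}$ meets $P$ at least twice. Hence
\begin{equation}\label{lower}
\int_P|n_y|\,dA\ge2\int_{-\delta}^\delta\int_\e^{1/10}\frac{dz\,dx}{z^2}=4\delta\Big(\frac1\e-10\Big).
\end{equation}
The Euclidean divergence theorem gives $-\int_{\partial W}n_z\,dA=2\Vol(W)$. Integrating $1\ge\sqrt{1-H^2}\,|n_y|-Hn_z$ over $P$, we obtain
$$\Area(P)\ge\sqrt{1-H^2}\int_P|n_y|\,dA+2H\Vol(W)-H\Area(P').$$
Together with \eqref{compare}, \eqref{upper} and \eqref{lower}, this yields
$$\sqrt{1-H^2}\le(1+H)\kappa+O\big(\e\log(1/\e)\big).$$
However,
$$\sqrt{1-H^2}-(1+H)\kappa=\frac{(1+H)(1-2H)}{\sqrt{1-H^2}}>0 .$$
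So we have a contradiction when $\e_0$ is small. This completes the proof of Theorem \ref{minim}. \qed

\section{Final Remarks}

\subsection{Other Hypotheses}

Section 4 uses \eqref{V} only through Lemma \ref{conf}, and there the radius may be allowed to depend on $A$. Suppose instead that $K\le-1$, and that every $\xi\in\PI X$ has arbitrarily small neighborhoods $V$ in $\ov X$ such that $X\sm V$ is convex with $C^2$ boundary. This is a form of the convexity condition used in \cite{RTe,CHR2}.

For $\xi\notin A$, choose such a $V$ with $\ov V\cap C(A)=\emptyset$, and let $d$ be the distance to $X\sm V$. The level sets of $d$ have principal curvatures at least $\tanh d$. So Lemma \ref{mp}(a) gives $\tanh d\le H_0$ on $\Sigma$, which excludes a fixed neighborhood of $\xi$. Lemma \ref{conf} follows by compactness, and Theorem \ref{main} holds for these manifolds as well.

Section 4 also uses little about $\Gamma$. It needs only that $\Omega^\pm$ are open disks with common boundary $\Gamma$. So $\Gamma$ may be any continuum which has exactly two complementary components and is the boundary of each, such as a pseudo-circle.

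\subsection{Open Questions}

Two questions about minimizing planes remain. First, we do not know whether every Jordan curve in $\PI\BH$ bounds an embedded minimizing $H$-plane when $1/2\le|H|<1$. The number $1/2$ comes from the flat bottom of our comparison disks, and we do not claim that it is optimal. Second, we do not know whether the pinching in Theorem \ref{minim}(a) can be replaced by \eqref{V}. Our proof uses it to show that every leaf has at least three asymptotic points.

\end{document}
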